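\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\step}[2]{\smallskip\noindent{\bf Step #1.} {\it #2.}}

\begin{document}
\title{Macroscopic blow-up behavior of radial solutions of the parabolic-elliptic Keller-Segel system in all dimensions $n\ge3$: classification and sharp remainder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We consider radial blow-up solutions of the parabolic-elliptic Keller-Segel system in a ball or in $\R^n$, for any $n\ge3$, with no assumption on monotonicity or on the blow-up rate. We prove that, unless a Dirac mass forms,
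$$u(x,t)=(1+o(1))\,V(x,t)\quad\hbox{as }(x,t)\to(0,T),$$
where $V$ is a nonflat self-similar solution, a shrinking steady state (only if $n\ge10$), or an explicit collapse of the diffusionless system. In the first case we also find the leading term of the $o(1)$, uniformly in space and time. Chabi and Souplet had obtained the first behavior, with no rate, for radially decreasing solutions of finite mass when $3\le n\le9$. For radially decreasing data we moreover remove the finite mass assumption, show that the final profile determines the type of blow-up, and prove that time monotone solutions are of type~I.
\end{abstract}

\section{Introduction}

Let $n\ge3$ and let $\Omega$ be a ball $B_R$ or the whole space $\R^n$. The subject of this paper is the system
\begin{equation}\label{KS}
\begin{cases}
u_t=\Delta u-\nabla\cdot(u\nabla v),\quad 0=\Delta v+u,&x\in\Omega,\ t>0,\\
\partial_\nu u-u\,\partial_\nu v=v=0,&x\in\partial\Omega,\ t>0,\\
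u(x,0)=u_0(x),&x\in\Omega,
\end{cases}
\end{equation}
whose second line is void if $\Omega=\R^n$, for data such that
\begin{equation}\label{data}
u_0\in L^\infty(\Omega),\quad u_0\ge0,\quad u_0\hbox{ radially symmetric.}
\end{equation}
It describes a population attracted by a substance that it emits, or a cloud of self-gravitating particles. We work with the maximal classical solution of \cite[Proposition 5.1]{CS} and suppose that its existence time $T$ is finite. Blow-up is of type~I if $(T-t)\|u(t)\|_\infty$ is bounded, and of type~II otherwise. We need the property
\begin{equation}\label{H}
u\hbox{ is bounded in }(\Omega\setminus B_\rho)\times(0,T)\hbox{ for every }\rho>0.
\end{equation}
It holds automatically when the mass is finite (Section~\ref{Spre}) and, as we shall prove, for all nonconstant nonincreasing data. It gives a meaning to the final profile $u(x,T)$ for $x\ne0$.

Our aim is the \emph{macroscopic} behavior of $u$, that is, an equivalent of $u(x,t)$ as $(x,t)\to(0,T)$ with no relation imposed between $|x|$ and $T-t$. Giga, Mizoguchi and Senba \cite{GMS} showed that radial type~I solutions are asymptotically self-similar in the regions $|x|\le K\sqrt{T-t}$. For nonincreasing data, Souplet and Winkler \cite{SW} proved that $u\le C|x|^{-2}$, and Bai and Zhou \cite{BZ} that $|x|^2u(x,T)$ has a limit, possibly zero. The closest work is that of Chabi and Souplet \cite{CS}. They proved macroscopic convergence to a nonflat self-similar solution for nonincreasing data of finite mass when $3\le n\le9$, and for nonincreasing single-point type~I blow-up in any dimension. Outside this class other mechanisms exist: concentrating steady states for $n\ge11$ \cite{MS07,HQSW}, a logarithmically corrected flat collapse for $n=3,4$ \cite{NNZ}, and collapsing rings \cite{HMV,CGMN}.

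Two families of special solutions enter the statements. Let $\varphi_\alpha$ solve
\begin{equation}\label{ode}
\varphi''+\Big(\frac{n+1}{y}-\frac y2\Big)\varphi'-\varphi+\varphi(n\varphi+y\varphi')=0,\qquad\varphi(0)=\alpha,\quad\varphi'(0)=0,
\end{equation}
and let $\mathcal S$ be the set of functions $U=n\varphi_\alpha+y\varphi_\alpha'$ for which $\varphi_\alpha$ is global and positive. Each $U\in\mathcal S$ gives a solution $(T-t)^{-1}U(|x|/\sqrt{T-t})$ in $\R^n$. The value $\alpha=1/n$ gives $U\equiv1$. For the other elements of $\mathcal S$, by \cite[Proposition 3.1, Lemma 3.7]{GMS} (see also \cite[Sections 1, 6, 9]{CS}),
\begin{equation}\label{gms}
y^2\varphi_\alpha\to L_\alpha\in(0,\infty),\quad y\varphi_\alpha'/\varphi_\alpha\to-2\quad(y\to\infty),\qquad\alpha\mapsto L_\alpha\hbox{ is injective.}
\end{equation}
Secondly, let $Q$ be the radial steady state in $\R^n$, defined by $\Delta\log Q+Q=0$, $Q(0)=1$. It is classical that $r^2Q(r)\to2(n-2)$ as $r\to\infty$.

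\section{Main results}

\subsection{Classification of the macroscopic behavior}

Throughout, $\eps(x,t)$ denotes a function tending to $0$ as $(x,t)\to(0,T)$.

\begin{theo}\label{T1}
Let $n\ge3$. Assume \eqref{data} and $T<\infty$. If $\Omega=\R^n$, assume $u_0\in L^1(\R^n)$ or, more generally, \eqref{H}. Then exactly one of the following holds.
\begin{itemize}
\item[(a)] (Self-similar collapse) For some $U\in\mathcal S\setminus\{1\}$,
$$u(x,t)=\frac{1+\eps(x,t)}{T-t}\,U\Big(\frac{|x|}{\sqrt{T-t}}\Big).$$
\item[(b)] (Quasi-stationary collapse) $n\ge10$, $(T-t)u(0,t)\to\infty$, and
$$u(x,t)=(1+\eps(x,t))\,u(0,t)\,Q\big(\sqrt{u(0,t)}\,|x|\big).$$
\item[(c)] (Diffusionless collapse) For some integer $k\ge n/(n-2)$,
$$u(x,t)=\frac{1+\eps(x,t)}{T-t+(1+\frac{2k}n)f(z)},\qquad\hbox{where $z\ge0$ solves }\ z^n\big(T-t+f(z)\big)=|x|^n.$$
If $k>n/(n-2)$, then $f(z)=cz^{2k}$ for some $c>0$. If $k=n/(n-2)$, so that $n\in\{3,4\}$, then $f(z)=\frac{n-2}{2n\gamma_n}z^{2k}/\log(2+1/z)$, with $\gamma_3=3188160$ and $\gamma_4=4608$.
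\item[(d)] (Dirac mass) $\lim_{\rho\to0}\lim_{t\to T}\int_{B_\rho}u(t)\,dx>0$, and $\|u(t)\|_\infty\ge c(T-t)^{-2(n-1)/n}$ near $T$, for some $c>0$.
\end{itemize}
\end{theo}

No Dirac mass forms in cases (a)--(c). The absence of a Dirac mass is therefore necessary and sufficient for one of the three profiles. Blow-up is of type~I exactly in cases (a) and (c).

\begin{cor}\label{C1}
In cases (a) and (b), $|x|^2u(x,T)\to L\in(0,\infty)$ as $x\to0$, with $L\ne2(n-2)$ in case (a) and $L=2(n-2)$ in case (b). In case (c), $u(x,T)\sim C|x|^{-2kn/(n+2k)}$ if $k>n/(n-2)$, and $u(x,T)\sim\frac{n-2}n\big(2\gamma_n|\log|x||\big)^{(n-2)/n}|x|^{-2}$ otherwise.
\end{cor}

\subsection{Sharp remainder in the self-similar case}

For $U=n\varphi+y\varphi'\in\mathcal S$, the linearization of \eqref{ode} is
\begin{equation}\label{defH}
\cH=\partial_y^2+\Big(\frac{n+1}y-\frac y2+y\varphi\Big)\partial_y+U+n\varphi-1.
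\end{equation}
It is self-adjoint, with simple discrete spectrum, for the measure $y^{n+1}\exp\big(-\frac{y^2}4+\int_0^y\xi\varphi(\xi)d\xi\big)dy$.

\begin{theo}\label{T2}
In case (a), suppose that $u$ is not itself the self-similar solution (this is automatic if the mass is finite). Then there are an eigenvalue $-\mu\le0$ of $\cH$, an eigenfunction $e$ and a function $\eta>0$ such that, with $y=|x|/\sqrt{T-t}$,
\begin{equation}\label{rem}
\eps(x,t)=\eta\big(T-t+|x|^2\big)\Big(\frac{ne(y)+ye'(y)}{(1+y^2)^\mu U(y)}+o(1)\Big)\quad\hbox{as }(x,t)\to(0,T).
\end{equation}
The fraction has a finite nonzero limit as $y\to\infty$. If $\mu>0$, then $\eta(\theta)=\theta^\mu$. If $\mu=0$, then $\eta$ is slowly varying and $c/|\log\theta|\le\eta(\theta)\to0$ as $\theta\to0$.
\end{theo}

Thus, whenever $0$ is not an eigenvalue, $\eps=O\big((T-t+|x|^2)^\mu\big)$ with an exact exponent $\mu>0$, and
$$u(x,T)=L|x|^{-2}+(\kappa+o(1))|x|^{2\mu-2},\qquad\kappa\ne0.$$

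\subsection{Radially decreasing and time monotone solutions}

\begin{theo}\label{T3}
Let $n\ge3$ and $T<\infty$. Let $u_0$ satisfy \eqref{data} and be nonincreasing in $|x|$, and nonconstant if $\Omega=\R^n$.
\begin{itemize}
\item[(i)] Property \eqref{H} holds. In particular, the origin is the only blow-up point.
\item[(ii)] Either (a) or (b) holds, hence (a) if $n\le9$. In every dimension,
$$\frac{C_1}{u(0,t)^{-1}+|x|^2}\le u(x,t)\le\frac{C_2}{u(0,t)^{-1}+|x|^2}\quad\hbox{near }(0,T),$$
and $|x|^2u(x,T)\to L\in(0,\infty)$. Blow-up is of type~II if and only if $L=2(n-2)$.
\item[(iii)] If $\int_{B_r}u(t)\,dx$ is nondecreasing in $t$ for every $r$, then (a) holds.
\end{itemize}
\end{theo}

\section{Remarks and discussion}

\begin{rem}{\bf(Earlier results)}
The convergence in \cite[Theorems 2.1, 2.2]{CS} is case (a) for nonincreasing data, and Theorem~\ref{T2} identifies its error term. Theorem~\ref{T3} answers the three questions of \cite[Remark 3.1]{CS}; the first goes back to \cite{SW}. Constant data in $\R^n$ blow up everywhere, so they must be excluded. The logarithmic final profile in Corollary~\ref{C1}, including its constant, is that of the solutions of \cite{NNZ}. The exponent in (d) is attained by the rings of \cite{CGMN}.
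\end{rem}

\begin{rem}{\bf(What is not proved)}
We give no profile in case (d) and no rate for $u(0,t)$ in case (b). We do not claim that every $k$ occurs in (c), or that (b) occurs for $n=10$. We have not excluded $\mu=0$ in Theorem~\ref{T2} for all profiles. For the stable explicit profile in dimension $3$, it is excluded by the spectral analysis of \cite{GS}.
\end{rem}

\section{Ideas of proofs}

\paragraph{The density estimate.} Monotonicity is replaced by a bound of the density by its average (Proposition~\ref{key}). If this bound fails, a thin dense shell appears. A maximum principle, for an auxiliary function in the spirit of \cite{FML,SW} but localized in the \emph{mass} variable, shows that the shell survives up to time $T$. It either reaches the origin, giving (d), or leaves an oscillation in the final profile. Only finitely many oscillations are possible.

\paragraph{Cases (a), (c) and the remainder.} Convergence in similarity variables follows \cite{GMS,CS}, and we observe that no type~I bound is needed. The passage to the macroscopic scale adapts \cite{MM09,CS}. Second order expansions for the semilinear heat equation are due to \cite{FK,HV}; we obtain ours from the Dirichlet quotient \cite{AN}. In the mass variable, the diffusionless dynamics, studied formally in \cite{BCKSV}, is stationary, so simple barriers give (c).

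\paragraph{Case (b).} No monotone energy in similarity variables is at hand. We combine intersection arguments, as in \cite{MM04,CFG,MS11}, with a Liouville theorem for limits of the rescaled core. For the Fujita equation, a theorem of this kind for solutions lying between two steady states is in \cite{PY}. Here no such ordering is known in advance.

\section{Preliminaries: averaged mass and basic estimates}\label{Spre}

Write $r=|x|$ and $\tau=T-t$, and put $R=\infty$ if $\Omega=\R^n$. Fix $r_0\in(0,R/4)$ with $8r_0^2<T$. Set
$$M(r,t)=\int_0^ru(\xi,t)\xi^{n-1}d\xi,\qquad w=r^{-n}M,\qquad\chi=r^2w,\qquad m(t)=w(0,t).$$
Then $u=nw+rw_r$, $r^2u=(n-2)\chi+r\chi_r$, and
\begin{gather}
w_t=w_{rr}+\tfrac{n+1}rw_r+uw,\label{eqw}\\
\cL M:=M_t-M_{rr}+\big(\tfrac{n-1}r-rw\big)M_r=0,\label{eqM}\\
\chi_t=\chi_{rr}+\tfrac{n-3+\chi}r\chi_r+\tfrac{n-2}{r^2}\chi(\chi-2).\label{eqchi}
\end{gather}
We view $w$ as a radial function on $\R^{n+2}$. In a ball, $w(R,t)$ is constant. The difference $Y=w_1-w_2$ of two solutions satisfies $Y_t=\Delta Y+rw_2Y_r+(u_1+nw_2)Y$.

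If the mass is finite, $M$ is bounded, and gradient estimates for \eqref{eqM} give \eqref{H}. Conversely, under \eqref{H}, testing $M_t=r^{n-1}u_r+uM$ with a cut-off and using Gronwall's lemma shows that $M$ is locally bounded up to time $T$. Hence, for $0<r<R$, $u$ extends smoothly to $t=T$, and it is positive by the strong maximum principle. Put $M_*=\lim_{r\to0}M(r,T)$.

We use three standard tools.
\begin{itemize}
\item[(Z)] \cite[Theorem 52.28, Remark 52.29]{QS}. Let $Y\not\equiv0$ solve a linear parabolic equation with locally bounded coefficients on an interval. At each end, suppose that $Y$ never vanishes, or vanishes identically, or that the end is the origin of a radial problem. Then the number of zeros is finite, nonincreasing in time, and drops at each multiple zero. In the radial case a zero at the origin is multiple. In particular, a radial solution that vanishes at the origin during a time interval vanishes identically in that interval \cite[Lemma 9.3]{CS}.
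\item[(BU)] \cite{ESS}. If $|Y_t-\Delta Y|\le C(|Y|+|\nabla Y|)$ and $|Y|\le Ce^{C|x|^2}$ outside a ball for $t_1<t\le t_2$, and $Y(t_2)=0$ there, then $Y\equiv0$ there.
\item[(IE)] Equation \eqref{eqchi} is scale invariant. So if $\chi\le A$ on $[r/2,2r]\times[t-r^2,t]$, interior estimates give $r^{i+2j}|\partial_r^i\partial_t^j\chi(r,t)|\le C_{ij}(A)$.
\end{itemize}
We denote by $\zeta$ a smooth nondecreasing function equal to $0$ on $[0,2]$ and to $1$ on $[3,\infty)$.

\begin{lem}\label{basic}
Let $0<\rho\le r_0$; property \eqref{H} is not needed here. For times in $(0,T)$, and with constants depending only on $n$ and $\theta>0$,
\begin{gather}
w(\rho,t)\le C(\rho^{-2}+\tau^{-1}),\label{kap}\\
w(\rho,t)\le Cw(\rho,t')\ \hbox{ if }0\le t'-t\le\rho^2,\qquad w(\rho,t)\le C_\theta\,m(t+\theta\rho^2).\label{har}
\end{gather}
Moreover,
\begin{equation}\label{reg}
\chi\le\tfrac12\hbox{ on }(0,\rho]\times[t-\rho^2,t]\quad\Longrightarrow\quad w(\cdot,t)\le\rho^{-2}\hbox{ on }[0,\rho].
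\end{equation}
\end{lem}

\begin{proof}
Since $M$ increases with $r$, we have $w(\cdot,t)\ge2^{-n}w(\rho,t)$ on $[\rho,2\rho]$. Let $I(t)$ be the average of $w$ against the first Dirichlet eigenfunction of $B_{2\rho}\subset\R^{n+2}$. This function is radially decreasing, so integration by parts gives $I'\ge\frac{n-2}2I^2-C\rho^{-2}I$, as in \cite{SW}. Since $I$ is finite up to $T$, \eqref{kap} follows. For \eqref{har}, compare $w$ with the Dirichlet heat flow in $B_{3\rho}$ of $2^{-n}w(\rho,t)\mathbf 1_{[\rho,2\rho]}$. For \eqref{reg}, use the supersolution $(r,t')\mapsto(r^2+\rho^2+t'-t)^{-1}$ of \eqref{eqw}.
\end{proof}

\section{The density estimate}

\begin{prop}\label{key}
Under the assumptions of Theorem~\ref{T1}, either (d) holds, or
\begin{equation}\label{dens}
u\le C(w+r^{-2})\quad\hbox{in }(0,r_0]\times[T/2,T).
\end{equation}
\end{prop}

\begin{proof}
Suppose that \eqref{dens} fails. Fix a large $K=K(n)$. For large $B$, let $(r_1,t_1)$ be a point of the above set, with $t_1$ minimal, at which $u=\omega:=Kw+Br^{-2}$. Then $(r_1,t_1)\to(0,T)$ as $B\to\infty$. Put $u_1=u(r_1,t_1)$ and $\lambda=u_1^{-1/2}\le r_1B^{-1/2}$. In Steps 1--3 the constants depend only on $n$, and $B\ge4K^2$.

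\step{1}{Width of the shell} For $t\le t_1$ we have $u\le\omega$, hence $-n\omega\le r\omega_r\le K\omega$. With \eqref{har}, this gives $\omega\le Cu_1$ in the box $|r-r_1|\le r_1/K$, $t_1-\lambda^2\le t\le t_1$. There,
$$u_t=u_{rr}+bu_r+u^2,\qquad b=\tfrac{n-1}r+rw,\qquad|b|\le Cr_1u_1/K,\qquad|b_r|\le Cu_1.$$
The solution of $X'=-b(X,t)$, $X(t_1)=r_1$, stays within $r_1/(2K)$ of $r_1$ during a backward time $c\lambda^2$. In the variables $(r-X(t))/\lambda$ and $(t-t_1)/\lambda^2$, the function $u/u_1$ is thus a bounded solution of a heat equation with bounded drift and source on $(-1,1)\times(-c,0]$. The interior gradient estimate gives $\delta\in(0,1)$ such that
$$u(r,t_1)\ge u_1/2\quad\hbox{for }r_1\le r\le r_1+\delta\lambda.$$

\step{2}{The shell cannot expand} Set $\sigma=\delta r_1^{n-1}\sqrt{u_1}/14$, $M_1=M(r_1,t_1)+4\sigma$ and $M_2=M_1+3\sigma$. Then $M(r_1+\delta\lambda,t_1)\ge M_2$. Since $w(r_1,t_1)\le u_1/K$ and $r_1\sqrt{u_1}\ge K$,
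\begin{equation}\label{small}
r_1^{n-2}M_2\le C\sigma^2/K,\qquad r_1^{n-2}\le C\sigma/K.
\end{equation}
Applying \eqref{kap} at $(2r_1,t_1)$, we get $M_2(T-t_1)\le Cr_1^n$. For $B$ large and $t\ge t_1$, also $M(r_0,t)>M(r_0/2,t_1)\ge M_2$. Comparison for $\cL$ on $[0,r_0]$ with the subsolution $M_2[\zeta(r/r_1)-C(t-t_1)r_1^{-2}]$ then gives
$$M(3r_1,t)\ge M_2-Cr_1^{n-2}>M_1+2\sigma,\qquad t_1\le t<T.$$
So the strip $\Sigma=\{|M-M_1|\le2\sigma,\ t_1\le t<T\}$ lies in $\{r\le3r_1\}$. By \eqref{small}, $\chi\ge cK$ and $r^{n-2}M\le C\sigma^2/K$ in $\Sigma$.

\step{3}{The shell persists} Let $g(M)=\frac1{100}\big(\sigma^2-(M-M_1)^2\big)$ and
$$J=r^{2n-2}\big(u-n(n-1)w\big)-g(M),\qquad\cL_1=\cL+\tfrac{2(n-1)}r\partial_r.$$
Direct computation gives
\begin{align*}
r^{2-2n}\cL_1(r^{2n-2}u)&=u^2-2(n-1)uw+2n(n-1)u/r^2,\\
r^{2-2n}\cL_1(r^{2n-2}w)&=-(n-2)w^2+2u/r^2+2n(n-2)w/r^2,\\
r^{2-2n}\cL_1g(M)&=-g''u^2+2(n-1)uwg'/M.
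\end{align*}
Therefore
$$r^{2-2n}\cL_1J=(1+g'')u^2-2(n-1)\Big(1+\frac{g'}M\Big)uw+n(n-1)(n-2)\Big(1-\frac{2n}\chi\Big)w^2.$$
In $\Sigma$ we have $|g''|,|g'|/M\le1/50$. Since $n(n-2)\ge\frac32(n-1)$, this quadratic form is positive for $K$ large. Also, for $K$ large, $n(n-1)r^{n-2}M\le\sigma^2/100$ in $\Sigma$. Hence $J>0$ on the lateral sides, where $g=-3\sigma^2/100$, and at $t=t_1$, where $r^{2n-2}u\ge\sigma^2$. By the maximum principle, $J\ge0$ in $\Sigma$.

\step{4}{Conclusion} Suppose first that $M':=M_1-\sigma/2<M_*$ for some large $B$. Since $M$ is bounded on $[0,r_0]$, \eqref{eqM} shows that a smooth average of $M$ over $[\rho,2\rho]$ has time derivative $O(\rho^{-n})$. Thus $M(2\rho,t)\ge M_*-C\tau\rho^{-n}$, and the curve $M=M'$ lies in $\{r\le C\tau^{1/n}\}$. On this curve $r^{2n-2}u\ge g(M')>0$. This is (d).

Otherwise $M_1>M_*$ for all large $B$, and the curve $M=M_1$ ends at a point $(r_B,T)$ with $0<r_B\le3r_1$. At that point $u\ge n(n-1)w$ and $\chi\ge1$. So $w_r(r_B,T)>0$, while $r_B\to0$ and $w(r_B,T)\to\infty$ as $B\to\infty$. Hence $w_r(\cdot,T)$ changes sign infinitely often near $0$. But $Y=w_r/r$ solves the radial equation
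$$Y_t=Y_{rr}+\big(\tfrac{n+3}r+rw\big)Y_r+\big((2n+2)w+rw_r\big)Y.$$
By (Z), for fixed $B$ its number of zeros in $[0,r_B]$ is bounded as $t\to T$, a contradiction.
\end{proof}

In Sections \ref{Ssim}--\ref{SII} we assume \eqref{H} and \eqref{dens}.

\section{Convergence in similarity variables and case (a)}\label{Ssim}

Put $y=r/\sqrt\tau$, $s=-\log\tau$ and $\phi(y,s)=\tau w(r,t)$. The $\varphi_\alpha$ are the steady states of the equation for $\phi$. We write $w_\alpha=\tau^{-1}\varphi_\alpha(y)$. With $U=n\varphi+y\varphi'$, equation \eqref{ode} reads
$$U'=y\big(\tfrac12-\varphi\big)U-\tfrac{n-2}2y\varphi.$$
While $\varphi>0$, we get $U\le U(0)e^{y^2/4}$. So $\varphi_\alpha$ either vanishes somewhere or is global and positive. In the latter case $U'<0$ at any zero of $U$, and \eqref{gms} gives $U>0$.

\begin{lem}\label{sim}
The limit $\ell=\lim_{t\to T}\tau m(t)\in[0,\infty]$ exists. If $\ell<\infty$, then $\phi(\cdot,s)\to\varphi_\ell$ in $C^2_{loc}([0,\infty))$.
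\end{lem}

\begin{proof}
If the limit does not exist, $\phi(0,s)$ takes every value $\alpha$ in some interval at arbitrarily large times. If one such $\varphi_\alpha$ vanishes at $y_\alpha$, this contradicts (Z) for $\phi-\varphi_\alpha$ on $[0,y_\alpha]$. Otherwise, by \eqref{gms}, we can choose $\alpha\ne1/n$ with $L_\alpha\ne\chi(r_0,T)$, and we contradict (Z) for $w-w_\alpha$ on $[0,r_0]$.

If $\ell<\infty$, then $\phi$ is bounded for bounded $y$, by \eqref{har}. Any limit $\Phi$ of time translates of $\phi$ satisfies $\Phi_s(0,\cdot)=0$. By (Z), $\Phi_s\equiv0$, so $\Phi=\varphi_\ell$.
\end{proof}

\begin{lem}\label{ext}
Suppose that $\chi(y\sqrt\tau,t)\to X(y)$ in $C^1_{loc}(0,\infty)$, where $X(y)\to L_0<\infty$ and $yX'(y)\to0$ as $y\to\infty$. Then $\chi$ is bounded near $(0,T)$, and $\chi\to L_0$, $r\chi_r\to0$ as $r\to0$ and $r^2/\tau\to\infty$.
\end{lem}

\begin{proof}
By \eqref{dens}, $|r\chi_r|\le C(1+\chi)$. Let $A=2+\sup_{y\ge1/2}X$. By (IE), there is $C_A$ such that, for small $r$,
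$$\chi(r,\cdot)\le A\hbox{ on }[t-r^2,t]\quad\Longrightarrow\quad r^2|\chi_t|+r^3|\chi_{rt}|\le C_A\hbox{ at }(r,t).$$
Take $K>1+C_A$. For small $r$, $\chi(r,\cdot)\le A-1$ on $[T-4r^2,T-r^2/K^2]$. By continuity, $\chi(r,\cdot)\le A-1+C_A/K^2<A$ up to time $T$. On $[T-r^2/K^2,T)$, the functions $\chi$ and $r\chi_r$ thus differ from $X(K)$ and $KX'(K)$ by at most $C_A/K^2+o(1)$. Let $K\to\infty$. For $r\le\sqrt\tau$, boundedness follows from \eqref{kap}.
\end{proof}

\begin{prop}\label{Pa}
We have $\ell\ne0$. If $\ell\notin\{1/n,\infty\}$, then (a) holds and $L_\ell\ne2$.
\end{prop}

\begin{proof}
If $\ell=0$, the two lemmas give $\chi\to0$ as $(r,t)\to(0,T)$. By \eqref{reg} and interior estimates, $w$ and $u$ are bounded near the origin, so there is no blow-up.

If $\ell\notin\{0,1/n,\infty\}$, then (a) follows from Lemma~\ref{sim} and $U>0$ for bounded $y$, and from Lemma~\ref{ext} and \eqref{gms} for $y\to\infty$. If $L_\ell=2$, (BU) would make $w_\ell$ equal to the steady state $2r^{-2}$, which is absurd.
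\end{proof}

\section{Second order asymptotics: Proof of Theorem~\ref{T2} and case (c)}

Let $0<\ell<\infty$ and $\varphi=\varphi_\ell$. By Lemma~\ref{sim}, \eqref{kap}, \eqref{dens} and \eqref{H}, blow-up is of type~I. Norms and scalar products refer to the measure attached to \eqref{defH}.

If $\ell=1/n$, the eigenvalues of $\cH$ are $1-2\nu k$, $k\ge0$, where $\nu=\frac{n-2}{2n}$. The eigenfunctions are monic even polynomials $H_k$ of degree $2k$. If $\ell\ne1/n$, the equation $\cH e=-\mu e$ has the form $e''-(\frac y2+O(y^{-1}))e'+(\mu-1+O(y^{-2}))e=0$. Standard asymptotic integration shows that any eigenfunction satisfies
\begin{equation}\label{easym}
y^{2-2\mu}e(y)\to\kappa_0\ne0,\qquad ye'/e\to2\mu-2\qquad(y\to\infty).
\end{equation}

\begin{lem}\label{spec}
If $w\not\equiv w_\ell$, there are an eigenvalue $-\mu\le0$, an eigenfunction $e$, and a nonvanishing function $a(s)\to0$ such that
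$$\frac{\phi-\varphi}{a(s)}\to e\hbox{ in }C^1_{loc},\qquad a'=-\mu a+(\gamma+o(1))a^2,\qquad\gamma=\frac{\langle(ne+ye')e,e\rangle}{\|e\|^2}.$$
\end{lem}

\begin{proof}
\step{1}{Localization} The function $\psi=\phi-\varphi$ solves
\begin{equation}\label{eqpsi}
\psi_s=\cH\psi+\cV\psi,
\end{equation}
where $\cV=n\psi+y\psi_y=\tau u-U$ is bounded. If $\ell=1/n$, put $r_*=r_0$ and $\psi_\infty=-1/n$.

If $\ell\ne1/n$, there is $r_*\in(0,R)$ with $c_*:=(w-w_\ell)(r_*,T)\ne0$. In $\R^n$ this follows from (BU). In a ball, $\chi(\cdot,T)\equiv L_\ell$ and $\chi_t(R,T)=0$ would force $L_\ell=2$ by \eqref{eqchi}. We put $\psi_\infty=c_*\tau$.

In both cases, modify $\psi$ by a cut-off in the variable $r$, passing to $\psi_\infty$ in a small neighborhood of $r_*$, and extend it by $\psi_\infty$. For large $s$, in the modified region, $|\psi|\ge|\psi_\infty|/2$ and $|\psi_s-\cH\psi|\le C\psi_\infty^2$. So \eqref{eqpsi} holds for all $y\ge0$, with a potential that is unchanged near $r=0$ and satisfies
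$$|\cV|\le C\min(1,|\psi|+y|\psi_y|).$$
Moreover $0<\|\psi(s)\|\to0$.

\step{2}{The Dirichlet quotient is bounded} Let $\hat\psi=\psi/\|\psi\|$ and $N=-\langle\cH\hat\psi,\hat\psi\rangle\ge-C$. Then
\begin{equation}\label{N}
(\log\|\psi\|)'=-N+O(1),\qquad N'\le-\|(\cH+N)\hat\psi\|^2+\|\cV\hat\psi\|^2\le C.
\end{equation}
The exponent $\frac{y^2}4-\int_0^y\xi\varphi$ is uniformly convex in $\R^{n+2}$ up to a bounded perturbation. The associated Markov semigroup is therefore hypercontractive \cite[Chapter 5]{BGL}. Since $\cV$ is bounded, comparison gives $\|\psi(s)\|_p\le C_p\|\psi(s-\theta_p)\|$ for each $p<\infty$ and some $\theta_p>0$. Also $\|\cV\|_4^4\le C\|\cV\|_1\le C(1+|N|)^{1/2}\|\psi\|$. Hence
\begin{equation}\label{Vpsi}
\|\cV\hat\psi\|^2\le C(1+|N|)^{1/4}\|\psi(s)\|^{1/2}\,\frac{\|\psi(s-\theta_4)\|^2}{\|\psi(s)\|^2}.
\end{equation}
Suppose that $N$ first reaches a large value $3A$ at $s_3$. Let $s_1<s_2$ be the last earlier times at which $N=A$ and $N=2A$. By \eqref{N}, $s_2-s_1\ge cA$. On $[s_2,s_3]$, the quotient in \eqref{Vpsi} is at most $e^{CA}$, and $\|\psi(s)\|\le Ce^{-A(s-s_1)/2}$. Thus $A=\int_{s_2}^{s_3}N'\le e^{CA-cA^2}$, which is false for large $A$.

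\step{3}{Convergence} Now $\hat\psi$ is bounded in $H^1$, in every $L^p$ and in $C^2_{loc}$, and $\|\cV\hat\psi\|\to0$. So
$$N'\le-{\rm dist}(N,{\rm spec}(-\cH))^2+o(1).$$
A level outside the spectrum cannot be crossed upwards at large times. Hence $N$ converges, and its limit is an eigenvalue $\mu$ of $-\cH$. By \eqref{N} and \eqref{eqpsi}, the integrals of $\|(\cH+N)\hat\psi\|^2$ and $\|\hat\psi_s\|^2$ over $[s,s+1]$ tend to $0$. As $\mu$ is simple, $\hat\psi$ converges to an eigenfunction $e$.

Put $a=\langle\psi,e\rangle/\|e\|^2$, so that $a'=-\mu a+\langle\cV\psi,e\rangle/\|e\|^2$. The functions $\cV\psi e/a^2$ converge locally to $(ne+ye')e^2$, and are uniformly integrable by H\"older's inequality. This gives the equation for $a$. Finally, $\mu\ge0$ because $a\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
In case (a), \eqref{dens} holds by Proposition~\ref{key}, and $\ell=U(0)/n$. If $\mu>0$, normalize $e$ so that $a\sim e^{-\mu s}$, and put $\eta(\theta)=\theta^\mu$. If $\mu=0$, choose the sign of $e$ so that $a>0$. Then $a'/a\to0$ and $a\ge c/s$, and we let $\eta(e^{-s})$ be a mollification of $a(s)$.

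In both cases $\eta(\tau)\sim a(s)$, $\eta$ is regularly varying of index $\mu$, and $|\theta\eta'|+|\theta^2\eta''|\le C\eta$. Lemma~\ref{spec} gives \eqref{rem} for bounded $y$.

Let $Y=r^2(w-w_\ell)$. By Lemma~\ref{ext} and (IE), $Y_t=Y_{rr}+b_1Y_r/r+b_2Y/r^2$, where $b_1,b_2$ and their scaled derivatives are bounded. For $C_1$ large, $\eta(r^2)(1-C_1\tau/r^2)$ is a supersolution in $\{y^2\ge2C_1,\ r\le r_0\}$. A large multiple of it dominates $|Y|$ on the parabolic boundary, by Lemma~\ref{spec}. So $|Y|\le C\eta(r^2)$ for $y\ge1/3$, and interior estimates give
$$|Y_t|+r|Y_{rt}|\le C\eta(r^2)r^{-2}\quad\hbox{for }y\ge1.$$
Therefore $r^2(u-\tau^{-1}U)=(n-2)Y+rY_r$ varies by at most $C\eta(r^2)K^{-2}$ during $[T-r^2/K^2,T)$. At the start of this interval it equals
$$\eta(r^2)\big(K^{2-2\mu}(ne(K)+Ke'(K))+o(1)\big).$$
By \eqref{easym}, $K^{2-2\mu}(ne(K)+Ke'(K))\to(n-2+2\mu)\kappa_0\ne0$ as $K\to\infty$. This proves \eqref{rem} for $y\to\infty$.
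\end{proof}

\begin{prop}\label{Pc}
If $\ell=1/n$, then (c) holds and $M_*=0$.
\end{prop}

\begin{proof}
\step{1}{Inner region} By Lemma~\ref{spec}, $n\phi-1=b(s)(H_k+o(1))$ in $C^1_{loc}$, with $\mu=2\nu k-1\ge0$. If $\mu>0$, then $b\sim-ce^{-\mu s}$ with $c\ne0$, and we put $f=cz^{2k}$. If $\mu=0$, then $b'=(\gamma_n+o(1))b^2$, where
$$\gamma_n=\langle(H_k+yH_k'/n)H_k,H_k\rangle/\|H_k\|^2.$$
With $\xi=\nu y^2/2$, we have $H_k=(2/\nu)^kp(\xi)$, where $p$ is the monic Laguerre polynomial for the weight $\xi^{n/2}e^{-\xi}$. The mean of $p+\frac2n\xi p'$ against $p^2\xi^{n/2}e^{-\xi}$ is $1845$ for $n=3$ and $72$ for $n=4$. This gives the stated values of $\gamma_n$. So $b\sim-1/(\gamma_ns)$, and we take $f$ as in (c). In both cases $f(K\tau^\nu)\sim-\tau bK^{2k}$.

Introduce
$$z=(nM)^{1/n},\qquad h=\frac1{nw}-\tau,\qquad q=\frac1u-\tau,\qquad\kappa=1+\frac{2k}n.$$
For bounded $y$, we have $z=(1+o(1))\tau^\nu y$ and $|h|+|q|+|f(z)|=o(\tau)$. On the curve $z=K\tau^\nu$, with $K$ large,
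\begin{equation}\label{match}
h=\big(1+O(K^{-2})+o(1)\big)f(z),\qquad q=\big(\kappa+O(K^{-2})+o(1)\big)f(z).
\end{equation}

\step{2}{Equations in the mass variable} In the coordinates $(M,t)$, we have $\cL=\partial_t-r^{2n-2}u^2\partial_M^2$. The function $Mh=r^n/n-\tau M$ is annihilated by $\cL$, and its $M$-derivative is $q$. Writing $'=M\partial_M$, we obtain
$$h_t=\frac{u^2}{r^2w^2}(h''+h'),\qquad q_t=\frac{u^2}{r^2w^2}(q''-q'-2uq'^2)+\frac{2(n-1)u}{r^2w}q'.$$
Let $\mathcal O=\{z\ge K\tau^\nu,\ r\le r_0,\ t\ge t_1\}$, with $K\ge2$ and $t_1$ close to $T$. In $\mathcal O$ we have $r\ge\sqrt\tau$. By \eqref{har}, $\chi(r,t)\ge c\chi(r,T-r^2)\ge c'$ there, so \eqref{dens} gives $u\le Cw$. By \eqref{kap}, $r^n=z^n/(nw)\ge cz^n\tau$.

\step{3}{Barriers} For $\delta\in(0,1)$, let
$$G=|f(z)|\big[\delta+Bz-C_1(1+Bz)\tau^{2\nu}z^{-2}\big],\qquad K^2\ge2C_1/\delta.$$
In $\mathcal O$, with constants independent of $\delta,B,C_1,K$,
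$$G\ge\tfrac12(\delta+Bz)|f|,\qquad G_t\ge cC_1(1+Bz)|f|r^{-2},\qquad|G'|+|G''|+|f'|+|f''|\le C(1+Bz)|f|.$$
For $C_1$ large, $h$ therefore cannot touch $f\pm G$ for the first time inside $\mathcal O$. Choose $K$ large and $t_1$ close to $T$, using \eqref{match}, and then $B$ large. Then $|h-f|<G$ on the parabolic boundary, hence in $\mathcal O$.

Since $h\ge-\tau$, letting $t\to T$ at a small fixed $z$ shows that $f>0$. Since $r^n=z^n(\tau+h)$, it also shows that $M_*=0$. As $\delta$ is arbitrary,
\begin{equation}\label{hasym}
r^n=(1+o(1))\,z^n(\tau+f(z))\quad\hbox{as }(r,t)\to(0,T).
\end{equation}
In particular $uf\le Cwf\le C$ in $\mathcal O$.

The same argument applies to $q$ and $\kappa f\pm G$. Indeed, at a touching point $u|\kappa f\pm G|=|1-\tau u|\le C$. Hence $u(1+Bz)f\le C$ and $uq'^2\le C(1+Bz)f$. We get $1/u=(1+o(1))(\tau+\kappa f(z))$. Finally, $f$ is increasing and $zf_z\le Cf$. So \eqref{hasym} allows us to replace $z$ by the solution of the equation in (c).
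\end{proof}

\section{Type II blow-up without Dirac mass: case (b)}\label{SII}

In this section $\ell=\infty$. Let $W_1$ be the regular steady state of \eqref{eqw} with $W_1(0)=1$, and let $W_a(r)=aW_1(\sqrt a\,r)$. The density of $W_1$ is $nQ(\sqrt n\,r)$.

\begin{lem}\label{core}
For $t$ near $T$, the number of zeros of $\chi(\cdot,t)-2$ in a fixed interval $(0,r_*)$ is bounded, $0<m'\le Cm^2$, and $w\le Cm$ on $[0,r_0]$. Consequently, for any $t_j\to T$ and $m_j=m(t_j)$, a subsequence of
$$m_j^{-1}w\big(r/\sqrt{m_j},\,t_j+t/m_j\big)$$
converges smoothly on compact subsets of $[0,\infty)\times(-\infty,0]$ and of $(0,\infty)\times\R$. The limit $\tilde w$ has $r^2\tilde w$ bounded. For some sequence, $\tilde w(\cdot,0)=W_1$. Moreover, $n\ge10$.
\end{lem}

\begin{proof}
In a ball, $\chi-2$ is constant and $w_t=0$ on $r=R$. In $\R^n$, (BU) shows that $\chi(\cdot,T)\not\equiv2$. By \eqref{eqchi}, one of the functions $w_t$ and $2w+rw_r-2\tau w_t$ is then nonzero at some point $(r,T)$. Both solve the linearization of \eqref{eqw}. In all cases, (Z) bounds the number of zeros of $\chi-2$, which is negative near $r=0$. It also shows that $m'$ or $(\tau m)'$ does not vanish near $T$. Since $\tau m\to\infty$, we get $m'>0$.

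By \eqref{kap} and (IE), $r^2|\chi_t|\le C$ for $r\le\sqrt\tau$. With \eqref{har}, this gives $\chi(r,t)\le C\theta+C_\theta r^2m(t)$ for $\theta\in(0,1)$. So $\chi\le1/2$ when $r^2m\le\delta$, for some $\delta>0$. Now \eqref{reg} with $\rho^2=\delta/m(t)$, together with \eqref{kap}, gives $w\le Cm$. Interior estimates give the compactness and $m'\le Cm^2$.

Suppose that $m(t-1/m(t))\le(1-c)m(t)$ for all $t$ near $T$. Starting from $t_0$ near $T$, put $t_{i+1}=t_i-1/m(t_i)$. Then $1/m(t_i)\ge c(t_0-t_i)$. The steps are $o(T-t_i)$, so $2\le(T-t_i)/(T-t_0)\le3$ for some $i$. For this $i$, $(T-t_i)m(t_i)\le2/c$, which contradicts $\ell=\infty$.

Hence some limit satisfies $\tilde w(0,t)=1$ on $[-1,0]$. By (Z) applied to $\tilde w_t$, we get $\tilde w(\cdot,0)=W_1$. If $n\le9$, $r^2W_1-2$ changes sign infinitely often \cite[Lemma 2.4]{MS11}, which contradicts the bound on the zeros.
\end{proof}

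\begin{lem}\label{rig}
If $t_j\to T$, $r_j\le K\sqrt{T-t_j}$ and $r_j^2m(t_j)\to\infty$, then $\chi\to2$ and $r\chi_r\to0$ along $(r_j,t_j)$.
\end{lem}

\begin{lem}\label{liou}
Let $n\ge10$. There is $\eps_0>0$ with the following property. Let $\chi$ be a bounded solution of \eqref{eqchi} on $(0,\infty)\times\R$ such that
\begin{itemize}
\item[(i)] for $t\le0$, $r^{-2}\chi$ is a smooth radial function and $cr^2/(1+r^2+|t|)\le\chi<2+\eps_0$, with $c>0$;
\item[(ii)] $\chi\to2$ as $r\to\infty$, uniformly in $t\ge0$, and $\chi(\cdot,0)-2$ changes sign finitely many times.
\end{itemize}
Then $\chi$ is independent of $t$ for $t\le0$.
\end{lem}

We postpone the proofs of these two lemmas and first deduce the result.

\begin{prop}\label{Pb}
If $\ell=\infty$, then (b) holds.
\end{prop}

\begin{proof}
Let $E(t)=\sup_{r\le\sqrt\tau}|w/W_{m(t)}-1|$. By Lemma~\ref{rig}, $E(t_j)\to0$ whenever the limit in Lemma~\ref{core} satisfies $\tilde w(\cdot,0)=W_1$. So $\liminf E=0$.

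Suppose that $\limsup E>0$. Then for some small $\eps_1<\eps_0/2$, there are $t_j'<t_j$ tending to $T$ with $E(t_j')\to0$, $E\le\eps_1$ on $[t_j',t_j]$, and $E(t_j)=\eps_1$. The limit along $t_j$ satisfies $\tilde w(0,0)=1$ and $\tilde w(\cdot,0)\ne W_1$, so it is not stationary.

If $m_j(t_j-t_j')$ were bounded along a subsequence, $\tilde w$ would equal some $W_a$ at a time $t\le0$, and it would remain so by uniqueness. Hence $|\tilde w/W_{\tilde w(0,t)}-1|\le\eps_1$ for all $t\le0$. We have $\tilde w(0,t)\ge(1+C|t|)^{-1}$, and $r^2W_1<2$ (see Step 1 of the proof of Lemma~\ref{liou}). So $r^2\tilde w$ satisfies (i). It satisfies (ii) by Lemmas \ref{core} and \ref{rig}. This contradicts Lemma~\ref{liou}.

Thus $E\to0$, and every limit satisfies $\tilde w(\cdot,0)=W_1$. This gives (b) where $r^2m$ is bounded. Lemma~\ref{rig} gives it where $r^2m\to\infty$ and $y$ is bounded. Lemma~\ref{ext} with $X\equiv2$ gives it where $y\to\infty$.
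\end{proof}

\begin{proof}[Proof of Lemma~\ref{rig}]
Let $\chi_j(r,t)=\chi(r_jr,t_j+r_j^2t)$ for $-1\le t\le\theta:=1/(2K^2)$. By \eqref{kap}, these functions are locally bounded, with $\chi_j\le C_0$ for $r\le1$. Let $\bar\chi$ be a limit. It suffices to show that $\bar\chi\equiv2$ for $0<t<\theta$. Suppose not.

\step{1}{Separation from $2$} Among the times in $(0,\theta)$ at which $\bar\chi\not\equiv2$, choose one at which $\bar\chi-2$ has the largest number of sign changes. These sign changes persist at nearby times, and no further one can appear. So $\bar\chi-2$ has a constant sign on some rectangle $(0,\rho]\times[t',t'+\rho^2]$, with $\rho<1$. By the strong maximum principle, we may suppose that the sign is strict.

There, $Y=|\bar\chi-2|$ satisfies $Y_t\ge Y_{rr}+\frac{n-3+\bar\chi}rY_r$. Compare it with the subsolution $c(r^2-\rho^2+2(t-t'))-\delta/r$, for $c$ small, and let $\delta\to0$. It follows that $Y\ge c'>0$ near $(0,t^*)$, where $t^*=t'+\frac34\rho^2$.

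Let $l$ be the lower limit of $\bar\chi$ at $(0,t^*)$ if $\bar\chi>2$, and the upper limit otherwise. Rescaling along a sequence that realizes $l$, we get a solution of \eqref{eqchi} with an interior minimum, respectively maximum, equal to $l$. In the first case $l(l-2)\le0$, which contradicts $l>2$. In the second case $l(l-2)\ge0$ and $l<2$, so $l=0$. Thus $\bar\chi\to0$ at $(0,t^*)$.

\step{2}{The core would disperse} Take $\delta_0\in(0,1/4)$ with $(n-2)\delta_0e^{2(C_0+1)}\le1$, and set
$$A(X)=(n-2)\delta_0e^{2(X-\delta_0)},\qquad G(X)=(n-2)X-A(X).$$
Then $G>0$ on $(\delta_0,C_0+1]$, $G(\delta_0)=0$ and $G'(\delta_0)>2$. So the solution of $\xi X'=-G(X)$, $X(1)=C_0+1$, decreases to $\delta_0$, and $\xi^2G(X(\xi))$ is bounded. For $X(r/\varrho)$, the right side of \eqref{eqchi} equals
$$-r^{-2}(2G+2-X)A\le-\delta_0r^{-2}.$$
Hence, for a small $\delta>0$ independent of $\rho$, and $\varrho(t)^2=\rho^2-\delta(t-t^*)$, the function $X(r/\varrho(t))$ is a supersolution for $r\ge\varrho(t)$.

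By Step 1, we can choose a new small $\rho$ such that $\chi_j(\rho,t)<\delta_0$ for $t^*\le t\le t^{**}:=t^*+(1+1/\delta)\rho^2<\theta$ and large $j$. Comparison on $\varrho(t)\le r\le\rho$ gives $\chi_j\le\delta_0$ on $(0,\rho]$ at time $t^*+\rho^2/\delta$. This persists up to $t^{**}$, since $\delta_0$ is a supersolution. By \eqref{reg}, $r_j^2m(t_j+r_j^2t^{**})\le\rho^{-2}$. As $m$ is increasing, this contradicts $r_j^2m(t_j)\to\infty$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{liou}]
Let $\beta\in(2,4]$ be the smaller root of $P(p)=p^2-(n-2)p+2(n-2)$. Then $d:=n-2\beta\ge2$.

\step{1}{Steady states} In the phase plane $(X,rX')$ of the stationary equation, $(2,0)$ is a stable node with slow eigenvalue $-\beta$. A trajectory $rX'=\Gamma(X)$ satisfies
$$\Gamma'=-(n-4+X)+(n-2)X(2-X)/\Gamma.$$
On the curve $\Gamma=\frac\beta2X(2-X)$, $0<X<2$, this slope is $2-X-\beta$, which is less than the slope $\beta(1-X)$ of the curve. So $0<\Gamma<\frac\beta2X(2-X)$ is an invariant region, and it contains $X^-:=r^2W_1$. Thus $X^-$ increases to $2$, with $\Gamma'\ge2-X-\beta$ and $\Gamma'\to-\beta$.

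Take also a trajectory entering the node from $X>2$ with slope $-\beta$. It gives a steady state $X^+$ on $[1,\infty)$, decreasing from $2+\eps_0$ to $2$. We extend it by $2+\eps_0$ on $(0,1)$. For $\eps_0$ small, on both branches,
\begin{equation}\label{leaf}
\Gamma'\ge-5,\qquad n-3+X+2\Gamma'\ge0,\qquad|\Gamma|\le5|X-2|,
\end{equation}
and $|X^\pm-2|$ is regularly varying of index $-\beta$ at infinity. The steady states $X^\pm(r/\lambda)$, $\lambda>0$, will be called leaves.

\step{2}{Decay at $t=0$} Let $p=\beta-1/4$. We claim that
\begin{equation}\label{decay}
\int_{\rho/4}^{\rho/2}|\chi(r,0)-2|\,dr\le C\rho^{1-p}\quad\hbox{for large }\rho.
\end{equation}
Let $\delta$ be small. By (ii), there is $r_1$ such that $|\chi-2|\le\delta$ for $r\ge r_1$, $t\ge0$, and $\varsigma(\chi(\cdot,0)-2)\ge0$ for $r\ge r_1$, where $\varsigma=\pm1$. Let $X$ be the leaf with $X(r_1)=2-\varsigma\delta$. By comparison, $Y=\varsigma(\chi-X)\ge0$ for $r\ge r_1$, $t\ge0$. With $\bar\chi=(\chi+X)/2$,
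$$Y_t=Y_{rr}+r^{-1}\big((n-3+\bar\chi)Y\big)_r+2(n-2)(\bar\chi-1)r^{-2}Y.$$
The formal adjoint of the right side maps $r^{1+b}$ to $(P(b)+O(\delta))r^{b-1}$. Let
$$\Psi=r^{1+p}-\varrho^{-1/4}r^{1+\beta},\qquad r_1\le r\le\varrho,\qquad\varrho^2=\rho^2-\delta t.$$
The adjoint maps $\Psi$ to $(P(p)+O(\delta))r^{p-1}$, where $P(p)>0$, and $\Psi_t\ge-\delta r^{p-1}$. The boundary term at $r=\varrho$ is nonnegative, and that at $r=r_1$ is bounded. Hence $\frac d{dt}\int_{r_1}^\varrho Y\Psi\,dr\ge-C$. Integrating until $\varrho=r_1$ gives $\int_{r_1}^\rho(Y\Psi)(r,0)\,dr\le C\rho^2$. Since $|\chi-2|\le Y$ at $t=0$, \eqref{decay} follows.

\step{3}{Amplitudes} For $t\le0$, define $\lambda_\pm(r,t)$ by $\chi=X^\pm(r/\lambda_\pm)$ where $\pm(\chi-2)>0$, and $\lambda_\pm=0$ elsewhere. These functions are continuous, and $\lambda_-$ is smooth and even at $r=0$. Where $\lambda=\lambda_\pm$ is positive, $Y=\lambda^5$ satisfies, by \eqref{leaf},
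$$Y_t-Y_{rr}-\frac{n-3+\chi+2\Gamma'(\chi)}rY_r=-5(5+\Gamma'(\chi))\,Y\frac{\lambda_r^2}{\lambda^2}\le0.$$
Let $D_\rho=[0,\rho]\times[-\rho^2,0]$ and $\Lambda_\pm(\rho)=\max_{D_\rho}\lambda_\pm$. By (i), $\Lambda_->0$ and $\Lambda_\pm(\rho)\le C\rho$ for $\rho\ge1$. The drift above is nonnegative, so $e^{-t/(\delta\rho)^2}\cos(r/(\delta\rho))$ is a supersolution on $[0,\delta\rho]$. Therefore, for $0<\delta<1$,
\begin{equation}\label{inner}
\Lambda_\pm(\rho)^5\le\max_{[\delta\rho,\rho]\times[-4\rho^2,0]}\lambda_\pm^5+2e^{-3/\delta^2}\Lambda_\pm(2\rho)^5.
\end{equation}
Let $\Pi=\Lambda_-\Lambda_+$ if $\Lambda_+\not\equiv0$, and $\Pi=\Lambda_-$ otherwise. Consider $\rho_k\to\infty$ and $\sigma>0$ such that
\begin{equation}\label{doub}
\Pi(A\rho_k)\le A^\sigma\Pi(\rho_k)\quad\hbox{for all }A\ge1.
\end{equation}
Each $\Lambda_\pm$ is nondecreasing, so it satisfies \eqref{doub} too. Put
$$\omega_k^\pm=\big|X^\pm(\rho_k/\Lambda_\pm(\rho_k))-2\big|,\qquad\omega_k=\max\omega_k^\pm,\qquad Z_k(r,t)=\frac{\chi(\rho_kr,\rho_k^2t)-2}{\omega_k},$$
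with $\omega_k^+=0$ if $\Lambda_+\equiv0$. By \eqref{leaf}, $|Z_k|\le\max(1,(A^\sigma/r)^5)$ on $D_A$. Along a subsequence, $Z_k\to Z$ locally in $r>0$, $t\le0$, where
\begin{equation}\label{eqZ}
Z_t=Z_{rr}+\tfrac{n-3+\chi_\infty}rZ_r+\tfrac{(n-2)\chi_\infty}{r^2}Z,\qquad\chi_\infty=\lim(2+\omega_kZ_k)\hbox{ is bounded.}
\end{equation}
By \eqref{inner}, for each $\theta<1$ and each sign with $\Lambda_\pm\not\equiv0$, there is $\delta>0$ such that
\begin{equation}\label{nondeg}
\lambda_\pm(\rho_kr_k,\rho_k^2t_k)\ge\theta\Lambda_\pm(\rho_k)\quad\hbox{for some }(r_k,t_k)\in[\delta,1]\times[-4,0].
\end{equation}
At these points $\pm Z_k\ge\theta^5\omega_k^\pm/\omega_k$. Hence $Z\not\equiv0$. If $\Lambda_+\not\equiv0$, then $Z_k$ takes both signs on a fixed compact set, so $Z$ has a zero.

\step{4}{Slow growth} We claim that $\Pi(\rho)\le C\rho^{1/4}$. Otherwise, take $\rho_k'\to\infty$ with $\Pi(\rho_k')\ge\rho_k'^{1/4}$, and let $\rho_k$ maximize $\rho^{-3}\Pi(\rho)$ on $[\rho_k',\infty)$. Then \eqref{doub} holds with $\sigma=3$, and one of $\Lambda_\pm(\rho_k)$ is at least $\rho_k^{1/8}$. So $\omega_k\ge\rho_k^{-7\beta/8-o(1)}$. Since $7\beta/8<p$, \eqref{decay} gives $Z(\cdot,0)=0$. By (BU), $Z\equiv0$, a contradiction.

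\step{5}{Conclusion} Now let $\rho_k$ maximize $\rho^{-1/3}\Pi(\rho)$ on $[k,\infty)$, so that \eqref{doub} holds with $\sigma=1/3$. By Step 4, $\omega_k\to0$. By \eqref{eqZ} and regular variation, $F=r^\beta Z$ satisfies
$$F_t=F_{rr}+\tfrac{d-1}rF_r,\qquad|F|\le A^{\beta/3}\le A^{4/3}\hbox{ on }D_A\quad(A\ge1).$$
The Bessel process of dimension $d\ge2$ does not hit the origin \cite[Chapter XI]{RY}. So $F(r,t)=\int_0^\infty k_\theta(r,\xi)F(\xi,t-\theta)\xi^{d-1}d\xi$ for all $\theta>0$, where $k_\theta$ is its transition kernel. For fixed $r$ and large $\theta$, the explicit formula for this kernel gives
$$|k_\theta(r,\xi)-k_\theta(0,\xi)|\le C\theta^{-1-d/2}e^{-\xi^2/(8\theta)}.$$
Letting $\theta\to\infty$ shows that $F$ is independent of $r$, hence constant.

Since $Z\not\equiv0$, it has no zero. Thus $\Lambda_+\equiv0$, that is, $\chi\le2$. By \eqref{nondeg} with $\theta\to1$, and $|F|\le1$ on $D_1$, we get $F\equiv-1$.

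Let $X_k=X^-(r/\Lambda_-(\rho_k))$. On $D_{\rho_k}$, the function $Y=(\chi-X_k)/(2-X_k)$ takes values in $[0,1]$. For each $\delta\in(0,1)$ it tends to $0$ uniformly on $r=\delta\rho_k$, because $F\equiv-1$. With $b=\Gamma(X_k)/(2-X_k)\le\beta X_k/2$, it satisfies
$$Y_t-Y_{rr}-\frac{n-3+\chi-2b}rY_r=-\frac{n-2-b}{r^2}\,Y(1-Y)\le0,$$
and $n-3+\chi-2b\ge d-1>0$. The cosine barrier of Step 3 gives $Y\le o(1)+2e^{-1/(2\delta^2)}$ on $[0,\delta\rho_k]\times[-\rho_k^2/2,0]$. Hence $\chi-X_k\to0$ at every point with $t\le0$. As the $X_k$ are stationary, so is $\chi$.
\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T3}}

\begin{proof}[Proof of Theorem~\ref{T1} and Corollary~\ref{C1}]
If (d) fails, \eqref{dens} holds by Proposition~\ref{key}. Lemma~\ref{sim} and Propositions \ref{Pa}, \ref{Pc}, \ref{Pb} then give (a), (c) or (b). These cases are distinguished by $\lim\tau u(0,t)$, and integrating any of the three formulas gives $M_*=0$. The corollary follows by letting $t\to T$, with $L=(n-2)L_\ell\ne2(n-2)$ in case (a).
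\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
(i) We may assume $\Omega=\R^n$. Recall that $u_r\le0$ \cite[Proposition 5.1]{CS}, and let $c_0=\lim_{r\to\infty}u_0$.

We first show that $c_0T<1$. Otherwise put $\tau_0=1/c_0-t\le\tau$. The function $g=\tau_0M-r^n/n$ satisfies $\cL g=0$. Initially it is nonnegative, and it is at least some $\delta>0$ for large $r$. While $\tau_0>0$, the drift of $\cL$ grows at most linearly and $|g|\le Cr^n$, so the maximum principle applies. It gives $g\ge0$, that is, $w\ge1/(n\tau_0)$. Therefore
$$\underline g=\delta\Big[\zeta\Big(\frac r{A\tau_0^{1/n}}\Big)-\frac C{A^2}\int_0^t\tau_0^{-2/n}dt'\Big]$$
is a subsolution, and it lies below $g$ at $t=0$ for $A$ large. The integral is bounded because $n\ge3$. So, for $A$ large, $g\ge\delta/2$ at $r=3A\tau_0^{1/n}$. At that point $w\ge c\tau_0^{-2}$, which contradicts \eqref{kap} as $\tau_0\to0$.

In the variable $\xi=r^n/n$, $u_r\le0$ gives $M_t\le MM_\xi$. Also $M(\xi,0)/\xi\to c_0$ as $\xi\to\infty$. Choose $\xi_0$ so large that $M_1:=M(\xi_0,0)+1$ satisfies $M_1T<\xi_0$. Along $\xi=\xi_0-M_1t$, we have $\frac d{dt}(M-M_1)\le u(M-M_1)$, hence $M<M_1$. So $M$ is bounded near the origin. Since $u\le nr^{-n}M$ and $u_r\le0$, \eqref{H} follows.

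(ii) By (i) and \cite[Theorem 1.1 and Section 2, Remark (vi)]{SW}, $u\le C|x|^{-2}$ near the origin. This excludes (d) and, by Corollary~\ref{C1}, also (c). The remaining assertions follow from Corollary~\ref{C1} and from $U(y),Q(y)\asymp(1+y^2)^{-1}$.

(iii) Suppose that (b) holds and $Y:=\chi_t\ge0$. By $m'>0$ and the strong maximum principle, $Y>0$ for small $r>0$ and $t\le T$ close to $T$. With $\xi=\log r$,
$$r^2Y_t=Y_{\xi\xi}+(n-4+\chi)Y_\xi+\big(\chi_\xi+2(n-2)(\chi-1)\big)Y.$$
Fix $p\in(2,\beta)$, so that $P(p)>0$ and $n-2-2p>0$. Let $G(y)=\sin\big(\sqrt{P(p)/2}\,\log(y/\delta)\big)$ from $y=\delta$ up to its first maximum, and $G=1$ afterwards. Take $\delta$ so small that $y^2<\min(1,n-2-2p)$ wherever $G$ is nonconstant.

By Lemmas \ref{ext} and \ref{rig}, $\chi\to2$ and $\chi_\xi\to0$ as $(r,t)\to(0,T)$ in $\{y\ge\delta\}$. Hence $r^{-p}G(y)$ is a subsolution in that region near $(0,T)$. Comparison gives $Y\ge cr^{-p}$ there for $y\ge1$. This contradicts the bound $|Y|\le Cr^{-2}$ given by (IE).
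\end{proof}

\end{document}
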